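\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={140mm,210mm},centering]{geometry}
\numberwithin{equation}{section}

\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Setup}[Thm]{Setup}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Obs}[Thm]{Observation}
\newtheorem{Constr}[Thm]{Construction}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\hv}{\widehat{v}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\LU}{\mathrm{LU}}

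\begin{document}

\title[Embedded local uniformization in dimension four]{Embedded local uniformization in dimension four by translating the valuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every function on an unramified excellent regular local ring of dimension four with infinite residue field can be made a monomial along every valuation of rational rank one.
The characteristic is arbitrary and may be mixed, and the function field is not extended.
The proof translates the valuation into general position and so reduces the problem to dimension three. The same reduction works in every dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Invariants read off Hironaka's characteristic polyhedron \cite{H} underlie the embedded resolution of excellent surfaces \cite{CJS} and the non-embedded resolution of quasi-excellent threefolds \cite{CP}.
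Cossart, Jannsen and Schober \cite{CJSc} showed that such numbers are intrinsic, with a view to finding invariants in dimension three and beyond.
The next case is that of a hypersurface in a regular scheme of dimension four.
It is difficult even along a single valuation, and the examples of Hauser and Perlega \cite{HP} show how badly the natural invariants can behave in higher dimension.
In this article we solve the problem along a large class of valuations, by an argument which needs no new invariant.

For a valuation $v$, we write $\cO_v$, $\fm_v$, $\kappa_v$ and $\Gamma_v$ for its ring, maximal ideal, residue field and value group.
A regular local ring $(R,\fm)$ is \emph{unramified} if it contains a field, or if its residue characteristic $p$ does not lie in $\fm^2$.

\begin{ThmIntro}\label{Thm:A}
Let $R$ be an unramified excellent regular local ring of dimension four with infinite residue field $k$.
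Let $v$ be a valuation of $\Frac(R)$ dominating $R$. Assume one of the following.
\begin{enumerate}
\item The rational rank of $v$ is one.
\item There is a regular system of parameters $(x_1,\ldots,x_4)$ of $R$, with $x_1=p$ in mixed characteristic, such that $v(x_1),v(x_2),v(x_3)$ span $\Gamma_v\otimes\IQ$.
\item The rank of $v$ is greater than one, or $\kappa_v$ is transcendental over $k$.
\end{enumerate}
Then, for all non-zero $f_1,\ldots,f_m\in\cO_v$, there is a regular local ring $S$ with $R\subset S\subset\cO_v$, essentially of finite type over $R$ and dominated by $v$, and there is a regular system of parameters of $S$ in which every $f_i$ is a monomial times a unit of $S$.
\end{ThmIntro}

Case (3) follows from \cite{CP} and \cite{CJS} by familiar arguments. The content of the theorem lies in (2) and its special case (1).
The valuations of rational rank one with algebraic residue extension are the ones farthest from being Abhyankar. Their value groups may be $p$-divisible, and we make no assumption on the defect or on the multiplicities of the $f_i$.

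Theorem \ref{Thm:A} comes from a statement valid in all dimensions.
Let $\LU(d)$ denote local uniformization with monomialization for quasi-excellent local domains of dimension at most $d$, in the form fixed in Definition \ref{Def:chart}. It is known for $d\leq3$.
Let $v$ be a valuation of rank one on a rational function field $F(y)$, non-trivial on $F$, and extend it to an algebraic closure. For non-zero $h\in F[y]$ we put
\begin{equation}\label{eq:delta}
\epsilon(h):=\max\{v(y-\alpha)\mid h(\alpha)=0\},\qquad
\delta:=\sup_h\epsilon(h)\in\IR\cup\{\infty\},
\end{equation}
where $\epsilon(h)=-\infty$ for constant $h$.
We call $v$ \emph{exceptional over $F$} if $\delta$ is attained, say first in degree $n$, if $\delta\notin v(F^\times)\otimes\IQ$, and if $\delta=\sup\{\epsilon(h)\mid \deg h<n\}$.
All other valuations of $F(y)$ are non-exceptional. This includes every $v$ which has the same rational rank on $F$ and on $F(y)$.

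\begin{ThmIntro}\label{Thm:B}
Assume $\LU(d)$, with $d\geq1$. Let $\Lambda$ be a quasi-excellent local domain of dimension at most $d$ with infinite residue field, and let $F:=\Frac(\Lambda)$.
Let $v$ be a valuation of $F(y)$ which dominates $\Lambda$, satisfies $v(y)\geq0$ and is not exceptional over $F$.
Then every non-zero element of $\Lambda[y]$ has a chart along $v$ (Definition \ref{Def:chart}). In particular, the conclusion of Theorem \ref{Thm:A} holds for $R=\Lambda[y]$.
\end{ThmIntro}

Here is the idea in the main case, where $v(F^\times)$ is dense in $\IR$ and $\delta$ is not attained.
Given $f\in\Lambda[y]$, we choose $r\in F$ with $\epsilon(f)<v(r)<\delta$.
The translations $y\mapsto y+\beta r$ are large enough to move $v$, and small enough to preserve $f$ up to terms of higher value.
The translates of $v$ form a family whose generic member $w$ has a transcendental residue field. Thus $w$ poses a problem of dimension $d$.
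A regular model for $w$ also serves almost all translates of $v$, and we translate it back.

\begin{CorIntro}\label{Cor:C}
Let $A$ be an infinite field, or an excellent discrete valuation ring with infinite residue field.
Let $X$ be an integral $A$-scheme of finite type which is birational over $A$ to a proper smooth $A$-scheme of dimension four.
Then every valuation of rational rank one centered on $X$ admits local uniformization on $X$.
\end{CorIntro}

We compare this with earlier work.
Local uniformization of varieties in characteristic zero is due to Zariski \cite{Z}.
In positive residue characteristic and dimension at least four, the published results known to us restrict the valuation or enlarge the function field.
Abhyankar valuations of function fields are treated in \cite{KK} and \cite{Cu}, and reduction of multiplicity in the absence of defect in \cite{CM}. Temkin \cite{Te} allows a purely inseparable extension, and Gabber \cite{ILO} a finite one.
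More recently, Perry and Schreieder \cite{PS} have reported on resolution in large characteristic.
The preprint \cite{Ti} announces resolution over perfect fields; we have not verified it and do not use it.
We know of no earlier result giving Theorem \ref{Thm:A}(1) in mixed characteristic.

Several of our tools are borrowed. Fibering in curves over a valued base is the method of \cite{Te}, and discs and key polynomials go back to MacLane \cite{Mac}.
Section \ref{sec:lower} follows the rank reduction of Novacoski and Spivakovsky \cite{NS}, and descent from the completion is used in a similar way in \cite{CP}.
The step we add is the translation argument of section \ref{sec:discs}.

Our results fall short of embedded resolution of threefolds.
They are local along a valuation, and $S$ is not shown to arise by blowing up regular centers.
Moreover, some valuations of rank one and rational rank at least two are not covered; Remark \ref{Rk:left} explains where the method stops.

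\medskip

Section \ref{sec:charts} fixes the notion of a chart and states the three-dimensional input.
Section \ref{sec:lower} treats the valuations which already live in lower dimension.
The translations are studied in section \ref{sec:discs}.
Theorems \ref{Thm:B} and \ref{Thm:A} are proved in sections \ref{sec:B} and \ref{sec:A}, and section \ref{sec:cor} contains the applications.

\section{Charts Along a Valuation}\label{sec:charts}

For a subring $B\subset\cO_v$, we denote by $B_v$ its localization at $\fm_v\cap B$.
A \emph{monomial} in a regular local ring is a unit times a product of powers of the members of some regular system of parameters.
Every divisor of a monomial is a monomial in the same parameters.

It will be useful to require that the denominators used to build a model become monomials as well.

\begin{Def}\label{Def:chart}
Let $R$ be a Noetherian domain, let $v$ be a valuation of $\Frac(R)$ with $R\subset\cO_v$, and let $0\neq f\in R$.
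A \emph{chart for $f$ over $R$} (along $v$) is a regular local ring
\[
S=R[a_1/g,\ldots,a_n/g]_v,\qquad a_i\in R,\quad 0\neq g\in fR,\quad a_i/g\in\cO_v,
\]
in which $g$ is a monomial. We write $S=R[a/g]_v$ and call $g$ the \emph{denominator}.
The pair $(R,v)$ is \emph{monomializable} if every non-zero $f\in R$ has a chart.

The statement $\LU(d)$ says that $(R,v)$ is monomializable whenever $R$ is a quasi-excellent local domain of dimension at most $d$ and $v$ dominates $R$.
\end{Def}

\begin{Lem}\label{Lem:trans}
Let $R'\subset\cO_v$ be a localization of $R[b_1/h,\ldots,b_l/h]$, where $b_j,h\in R$.
A chart for $fh$ over $R'$ with denominator $g'$ is a chart for $f$ over $R$, with a denominator of the form $uh^Ng'$, where $u$ is a unit of the chart.
In particular, if $(R',v)$ is monomializable, then so is $(R,v)$.
\end{Lem}

\begin{proof}
Let $S=R'[a'/g']_v$ and $g'=fhe$ with $e\in R'$.
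Choose $u\in R[b/h]$ with $v(u)=0$, and $N\geq0$, such that $uh^Ne$ and all $uh^Na_i'$ lie in $R$.
Then $g:=uh^Ng'$ lies in $fhR$. It is a monomial in $S$, because $h$ divides $g'$.
All $b_j/h$ and all $a_i'/g'$ belong to $g^{-1}R$, and $S=R[b/h,a'/g']_v$.
\end{proof}

\begin{Lem}\label{Lem:toric}
Let $S$ be a chart for $f$ over $R$ with denominator $g$. Let $m_1,\ldots,m_l\in\cO_v$ be units of $S[1/g]$.
Then there is a chart $S'\supset S$ for $f$ over $R$ which contains all $m_j$, and whose denominator is a power of $g$ times a unit of $S'$.
\end{Lem}

\begin{proof}
Write $m_j=m_j'/m_j''$, where $m_j',m_j''\in S$ divide a power of $g$.
The monomial ideals $\langle m_j',m_j''\rangle$ become locally principal after finitely many blowing-ups of strata of the normal crossings divisor $V(g)$ and of its total transforms. This is a classical combinatorial fact, see for example \cite{G}.
Let $S'$ be the local ring at the center of $v$. It is regular, $g$ is a monomial in it, and it contains $m_j$ because $v(m_j)\geq0$.
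Moreover, $S'=S[s/g^M]_v$ for some $M\geq2$ and finitely many $s_i\in S$.
So $S'$ is a chart for $fg$ over $S$, and Lemma \ref{Lem:trans} applies with $h=g$.
\end{proof}

\begin{Cor}\label{Cor:finite}
Let $(R,v)$ be monomializable and $0\neq f\in R$. Every finite set of non-zero elements of $\cO_v$ lies in a chart for $f$ over $R$ in which its members are monomials in a common system of parameters.
\end{Cor}

\begin{proof}
Write the given elements as fractions with numerators and denominators in $R$. Take a chart for the product of $f$ with all of these, and apply Lemma \ref{Lem:toric}.
\end{proof}

\begin{Thm}[\cite{CP}, \cite{CJS}]\label{Thm:LU3}
$\LU(3)$ holds.
\end{Thm}

\begin{proof}
We use two published results.
First, a reduced, separated, quasi-excellent Noetherian scheme of dimension at most three admits a proper birational morphism from a regular scheme (\cite{CP} Theorem 1.1).
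Second, let $Y$ be a reduced closed subscheme of dimension at most two of a regular excellent scheme $Z$. Then a finite sequence of blowing-ups with centers over $Y$ leads to a regular scheme on which the preimage of $Y$ is a simple normal crossings divisor (\cite{CJS} Theorem 0.3 and Corollary 0.4, in the numbering of the arXiv version).

Let $R$, $v$ and $f$ be given. The first result provides a regular ring $S_0=R[b/h]_v$. It is excellent and of dimension at most three.
Apply the second result to $V(fh)_{\mathrm{red}}\subset\Spec(S_0)$.
The composite of the blowing-ups is the blowing-up of an ideal $J$ which contains a power of $fh$.
Its local ring at the center of $v$ is $S=S_0[J/j]_v$ for some $j\in J$, and $j$ divides a power of $fh$ in $S$.
Hence $S$ is a chart for $fh$ over $S_0$ with denominator $fhj$. We conclude by Lemma \ref{Lem:trans}.
\end{proof}

\section{Valuations Which Live in Lower Dimension}\label{sec:lower}

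We begin by lifting charts from a closed subscheme.

\begin{Lem}\label{Lem:lift}
Let $R$ be a Noetherian domain and let $P$ be a prime ideal such that $R_P$ is regular, with regular parameters $z_1,\ldots,z_c\in R$.
Let $\bar v$ be a valuation of $\kappa(P)$ such that $(R/P,\bar v)$ is monomializable, and let $s\in R\setminus P$.
Then there are $g\in sR\setminus P$ and $a_1,\ldots,a_n\in R$ with the following properties.
The ring $B=R[a/g]$ maps into $\cO_{\bar v}$, its localization $S$ at the preimage of $\fm_{\bar v}$ is regular, and $gz_1\cdots z_c$ is a monomial in $S$.
\end{Lem}

\begin{proof}
After replacing $s$ by a multiple, we have $sP\subset\langle z\rangle$.
Let $\bar S=(R/P)[\bar a/\bar g]_{\bar v}$ be a chart for the class of $s$. Choose lifts $a_i\in R$ and $g\in sR$.
Put $B_1:=R[a/g]$, and let $P_1$ be the kernel of $B_1\to\kappa(P)$.
Since $z$ generates $P_1[1/g]$, we have $g^{N-1}P_1\subset\langle z\rangle B_1$ for some $N\geq1$.
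Set $z_i':=z_i/g^N$ and $B:=B_1[z']$. Then
\begin{equation}\label{eq:P1}
P_1\subset g\,\langle z'\rangle B .
\end{equation}
As $B=B_1+\langle z'\rangle B$, the kernel of $B\to\kappa(P)$ is $\langle z'\rangle B$. Hence $S/\langle z'\rangle=\bar S$.
The localization of $S$ at $\langle z'\rangle$ is $R_P$, so $\dim S\geq c+\dim\bar S$.
Therefore $S$ is regular, and $z'$ together with lifts of regular parameters of $\bar S$ is a regular system of parameters.

Let $S_1$ be the localization of $B_1$ at the preimage of $\fm_{\bar v}$.
Write $\bar g=\bar u\,\bar x^A$, with a unit $\bar u$ and regular parameters $\bar x$ of $\bar S$, and lift these to $u$ and $x$ in $S_1$.
Then $g-ux^A\in P_1S_1$. By \eqref{eq:P1}, $g$ is $x^A$ times a unit of $S$. Also $z_i=g^Nz_i'$.
Replacing $g$ by $g^N$ puts $B$ in the required form.
\end{proof}

We will use the dimension inequality (\cite{Mat} Theorem 15.5). If $R\subset R'$ is a local extension of local domains and $R$ is Noetherian, then
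\begin{equation}\label{eq:dim}
\dim R'+\mathrm{tr.deg}\big(\kappa(R')/\kappa(R)\big)\leq\dim R+\mathrm{tr.deg}\big(\Frac(R')/\Frac(R)\big).
\end{equation}

\begin{Prop}\label{Prop:lower}
Assume $\LU(d)$. Let $R$ be a quasi-excellent local domain of dimension at most $d+1$, and let $v$ dominate $R$.
If $\kappa_v$ is transcendental over $\kappa(R)$, or if $v$ has rank greater than one, then $(R,v)$ is monomializable.
\end{Prop}

\begin{proof}
Suppose $\rho\in\cO_v$ has a transcendental residue. Then $\dim R[\rho]_v\leq d$ by \eqref{eq:dim}, and we apply $\LU(d)$ and Lemma \ref{Lem:trans}.

Now let $v$ be composed of non-trivial valuations $w$ of $\Frac(R)$ and $\bar v$ of $\kappa_w$.
If $w$ does not dominate $R$, then $\dim R_w\leq d$.
If it does, then $\bar v$ is trivial on $\kappa(R)$, so $\kappa_w$ is transcendental over $\kappa(R)$.
In both cases $(R,w)$ is monomializable.

Let $T=R[a/g]_w$ be a chart for $f$ along $w$.
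A fraction $a_i/g$ which is not in $\cO_v$ is a unit of $T$, and we replace it by its inverse.
This gives a ring $R'=R[b/h]_v$ with $R'_w=T$, where $h$ is the product of $g$ and the $a_i$ in question. Note that $fh$ is a monomial in $T$.
Let $P$ be the center of $w$ on $R'$. It is non-zero, so $\dim R'/P\leq d$ by \eqref{eq:dim}.
Write $s_2fh=s_1z^A$, with regular parameters $z_i\in R'$ of $T$ and $s_1,s_2\in R'\setminus P$.
Apply Lemma \ref{Lem:lift} to $R'$, $P$ and $s=s_1s_2$.
We obtain a regular ring $S=R'[a'/g']_v$ in which $g'z_1\cdots z_c$ is a monomial. Then $fhg'$ is a monomial too.
Thus $S$ is a chart for $fh$ over $R'$, and hence a chart for $f$ over $R$.
\end{proof}

\begin{Rk}\label{Rk:ruled}
Let $\Lambda$ and $F$ be as in Theorem \ref{Thm:B}. Let $w$ be a valuation of $F(y)$ which dominates $\Lambda$, with $w(y)\geq0$.
Suppose the residue of some $\rho\in\cO_w$ is transcendental over $\kappa(\Lambda)$.
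Then $\dim\Lambda[y,\rho]_w\leq d$ by \eqref{eq:dim}. So $\LU(d)$ implies that $(\Lambda[y],w)$ is monomializable.
\end{Rk}

\section{Discs and Their Translations}\label{sec:discs}

Throughout this section we work in the following situation.

\begin{Setup}\label{Setup}
Assume $\LU(d)$. Let $\Lambda$ be a quasi-excellent local domain with $1\leq\dim\Lambda\leq d$ and infinite residue field $k$.
Put $F:=\Frac(\Lambda)$, $R:=\Lambda[y]$ and $K:=F(y)$.
Let $v$ be a valuation of $K$ with values in $\IR$ which dominates $\Lambda$, such that $v(y)\geq0$ and $\kappa_v$ is algebraic over $k$.
We extend $v$ to $\overline K$ and define $\epsilon(h)$ and $\delta$ by \eqref{eq:delta}.
\end{Setup}

\begin{Lem}\label{Lem:delta}
We have $\delta>0$. If $\delta$ is attained, then $\delta\notin v(F^\times)\otimes\IQ$, while $v(h)\in v(F^\times)\otimes\IQ$ for every non-zero $h\in F[y]$ with $\epsilon(h)<\delta$.
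\end{Lem}

\begin{proof}
The fields $\overline F$ and $\overline K$ have the same residue field, namely an algebraic closure of $k$. Applying this to the residue of $y$ gives $\delta>0$.
Let $\delta=v(y-\alpha_0)$ with $\alpha_0\in\overline F$.
If $\delta=v(c)$ for some $c\in\overline F$, choose $c'\in\overline F$ with the same residue as $(y-\alpha_0)/c$. Then $v(y-\alpha_0-cc')>\delta$, which is impossible.
Finally, $v(y-\alpha)<\delta$ implies $v(y-\alpha)=v(\alpha_0-\alpha)$, and this gives the last assertion.
\end{proof}

\begin{Constr}\label{Constr}
Fix $r\in\Lambda$ with $0<v(r)<\delta$. Let $b$ be an indeterminate. We give $K(b)$ the Gauss extension of $v$, whose residue field is $\kappa_v(b)$. Consider the $F$-embedding
\[
\theta:K\to K(b),\qquad y\mapsto y+rb,
\]
and put $w:=v\circ\theta$. This is the Gauss valuation of the disc of radius $r$ around $y$. It agrees with $v$ on $F$ and is non-negative on $R$. Through $\theta$, we regard $\kappa_w$ as a subfield of $\kappa_v(b)$.
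If $h^{[i]}$ denotes the $i$-th Hasse derivative of $h\in F[y]$, then
\begin{equation}\label{eq:w}
\theta(h)=\sum_i h^{[i]}r^ib^i,\qquad w(h)=\min_i v(h^{[i]}r^i),\qquad w(h^{[i]}r^i)\geq\min_{j\geq i}v(h^{[j]}r^j).
\end{equation}

For $\beta\in\Lambda$, let $\tau_\beta$ be the $F$-automorphism of $K$ given by $y\mapsto y+\beta r$, and put
\[
v_\beta:=v\circ\tau_\beta .
\]
We have $\tau_\beta(R)=R$.
Under $\theta$, the map $\tau_\beta$ corresponds to the substitution $b\mapsto b+\beta$. Hence it preserves $w$, and $\kappa_w$ is stable under $b\mapsto b+\bar\beta$, where $\bar\beta\in k$ is the residue of $\beta$.

We say that a statement holds for \emph{general} $\beta$ if it holds whenever $\bar\beta$ lies outside some finite subset of $k$.
A non-zero $h\in F[y]$ is a \emph{unit of the disc} if $\epsilon(h)<v(r)$.
\end{Constr}

\begin{Lem}\label{Lem:disc}
The following hold.
\begin{enumerate}
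\item Let $x\in K^\times$. For general $\beta$ we have $v_\beta(x)=w(x)$. If $w(x)\geq0$, then, for general $\beta$, the residue of $\tau_\beta(x)$ in $\kappa_v$ is the value at $b=\bar\beta$ of the residue of $\theta(x)$.
\item If $h$ is a unit of the disc, then $\theta(h)/h$ has residue $1$, and $w(h^{[i]}r^i/h)>0$ for all $i\geq1$.
\item The field $\kappa_w$ is transcendental over $k$. Hence $(R,w)$ is monomializable.
\end{enumerate}
\end{Lem}

\begin{proof}
For $0\neq h\in F[y]$, divide $\theta(h)\in K[b]$ by a coefficient of minimal value and pass to residues. We call the resulting non-zero element of $\kappa_v[b]$ the \emph{reduction} of $h$; it is defined up to a scalar. Factoring $h$ gives
\begin{equation}\label{eq:roots}
\theta(h)=h\cdot\prod_{h(\alpha)=0}\Big(1+\frac{r}{y-\alpha}\,b\Big),
\end{equation}
where the roots are repeated according to their multiplicity.

(1) We get $\tau_\beta(h)$ from $\theta(h)$ by setting $b=\beta$. So it suffices that $\bar\beta$ be a root of neither the reduction of the numerator of $x$ nor that of its denominator.

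(2) By \eqref{eq:roots}, $\theta(h)/h$ has residue $1$. Thus $v(h^{[j]}r^j)>v(h)=w(h)$ for $j\geq1$, and we use \eqref{eq:w}.

(3) As $v(r)<\delta$, there is an $h$ with $\epsilon(h)>v(r)$. By \eqref{eq:roots}, its reduction has some degree $N\geq1$.
Then $h^{[N]}r^N$ has the same $w$-value as $h$, and its reduction is constant. So $h/(h^{[N]}r^N)$ has a non-constant residue in $\kappa_v(b)$. The last assertion is Remark \ref{Rk:ruled}.
\end{proof}

The next proposition is the central step.

\begin{Prop}\label{Prop:move}
If $f\in R$ is a unit of the disc, then $f$ has a chart over $R$ along $v$.
\end{Prop}

\begin{proof}
By Lemma \ref{Lem:disc}(2), the elements $e_i:=f^{[i]}r^i/f$, $i\geq1$, lie in $\fm_w$. Only finitely many of them are non-zero.
By Lemma \ref{Lem:disc}(3) and Corollary \ref{Cor:finite}, there is a chart $T=B_w$ for $f$ along $w$ which contains them, where $B=R[a/g]$.
Let $P$ be the center of $w$ on $B$. Write $g=uz^A$, with regular parameters $z_1,\ldots,z_c\in B$ of $T$ and a unit $u$ of $T$.

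Since $w$ dominates $\Lambda$, the domain $B/P$ is of finite type over $k$.
So there is an $s\in B\setminus P$ such that $(B/P)[1/s]$ is regular, $P[1/s]=\langle z\rangle$, $u$ is a unit of $B[1/s]$, and all $e_i$ lie in $P[1/s]$.
We apply Lemma \ref{Lem:disc}(1) to $s$, to the $a_i/g$ and to generators of $P$.
For general $\beta$ we get
\[
B\subset\cO_{v_\beta},\qquad P\subset\fm_{v_\beta},\qquad v_\beta(s)=0.
\]
Such a $\beta$ exists because $k$ is infinite. Put $T_\beta:=B_{v_\beta}$.
The ideal $\langle z\rangle T_\beta$ is a prime of height $c$ with regular quotient.
Hence $T_\beta$ is regular, $z$ is part of a regular system of parameters, and $g$ is a monomial in $T_\beta$. Moreover, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\tau_{-\beta}(f)=f\cdot\Big(1+\sum_{i\geq1}(-\beta)^ie_i\Big),
\end{equation}
and the second factor is a unit of $T_\beta$.

We now translate back. The automorphism $\tau_\beta$ preserves $R$ and maps $\cO_{v_\beta}$ onto $\cO_v$. Therefore
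\[
S:=\tau_\beta(T_\beta)=R\big[\tau_\beta(a)/\tau_\beta(g)\big]_v
\]
is regular, and $\tau_\beta(g)$ is a monomial in $S$.
By \eqref{eq:taylor}, $f$ is a unit multiple of $\tau_\beta(f)$ in $S$, and $\tau_\beta(f)$ divides $\tau_\beta(g)$.
So $S$ is a chart for $f$ over $R$ with denominator $f\,\tau_\beta(g)$.
\end{proof}

When $\delta$ is attained, some polynomials have roots in every disc considered above. We can still make one of them a coordinate.

\begin{Prop}\label{Prop:key}
Let $Q\in F[y]$ have degree $n$ and $\epsilon(Q)>v(r)$. Assume that no root $\alpha$ of $Q$ satisfies $v(y-\alpha)=v(r)$, and that every non-zero polynomial of degree less than $n$ is a unit of the disc.
Let $N$ be the number of roots of $Q$ with $v(y-\alpha)>v(r)$, counted with multiplicity, and put
\[
q:=Q^{[N]}r^N,\qquad \rho:=Q/q .
\]
Then the chart $S$ in Proposition \ref{Prop:move} can be chosen so that it has a regular system of parameters $(z',\rho)$ and its denominator is a monomial in $z'$.
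\end{Prop}

\begin{proof}
By \eqref{eq:roots}, the reduction of $Q$ is $b^N$. Hence $q\neq0$ and $w(Q)=v(q)$. As $\deg q<n$, it is a unit of the disc, and $\theta(\rho)$ has residue $b^N$.

Expanding in powers of $Q$, we can write any non-zero $h\in F[y]$ as $\sum h_i\rho^i$, where each $h_i$ is zero or a unit of the disc.
By Lemma \ref{Lem:disc}(2), the reduction of $h$ is a polynomial in $b^N$. Thus $\kappa_w\subset\kappa_v(b^N)$.
Since $\kappa_w$ is stable under translations, we get
\begin{equation}\label{eq:kw}
\kappa_w\subset\kappa_v\big((b-\bar\beta)^N\big)\qquad\text{for all }\beta\in\Lambda .
\end{equation}

In the proof of Proposition \ref{Prop:move}, we choose $T$ and $s$ so that $B[1/s]$ also contains the elements $Q^{[i]}r^i/q\in\cO_w$, $i\geq0$, and $q^{[i]}r^i/q\in\fm_w$, $i\geq1$.
By Taylor's formula, $\sigma:=\tau_{-\beta}(\rho)$ then lies in $T_\beta$. Its residue in $\kappa_w$ is $(b-\bar\beta)^N$.

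Consider the regular local ring $D:=T_\beta/\langle z\rangle\subset\kappa_w$. It is essentially of finite type over $k$, and $\kappa_w$ has transcendence degree one over $k$. So $\dim D\leq1$.
By Lemma \ref{Lem:disc}(1), applied to $y$ and the $a_i/g$, the ring $\kappa_v[b]_{\langle b-\bar\beta\rangle}$ dominates $D$ for general $\beta$.
The class of $\sigma$ has order $N$ at $\bar\beta$, and by \eqref{eq:kw} no element of $D$ has a smaller positive order.
Hence $D$ is a discrete valuation ring with uniformizer $\sigma$, and $(z,\sigma)$ is a regular system of parameters of $T_\beta$.
Applying $\tau_\beta$ gives the assertion with $z'=\tau_\beta(z)$.
\end{proof}

\section{Discrete Value Groups and Proof of Theorem B}\label{sec:B}

If $v(F^\times)$ is discrete, there may be no radius between $\epsilon(f)$ and $\delta$. In this case we work over the valuation ring of $F$, where the problem has dimension two.

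\begin{Prop}\label{Prop:discrete}
In Setup \ref{Setup}, suppose that $v(F^\times)$ is discrete. Then $(R,v)$ is monomializable.
\end{Prop}

\begin{proof}
Let $\cO:=\cO_v\cap F$, with uniformizer $t$. By Lemma \ref{Lem:trans}, we may replace $\Lambda$ by $\Lambda[t]_v$. Let $0\neq f\in R$.

The ring $\cO[y]_v$ is regular of dimension two, and $\kappa_v$ is algebraic over its residue field.
Its iterated quadratic transforms along $v$ are therefore two-dimensional, and their union is $\cO_v$ (\cite{A} Lemma 12).
Choose $M$ with $v(t^M/f)\geq0$, and choose such a transform $T$ containing $t^M/f$.
The element $t$ is a monomial in $T$, and $f$ divides $t^M$.
The ring $T$ lies on the blowing-up of an ideal of $\cO[y]_v$ containing a power of $t$. As in the proof of Theorem \ref{Thm:LU3}, it is a chart for $ft$ over $\cO[y]$.
Write $T=C_v$ with $C=\cO[y,a/g]$. Let $(u_1,u_2)$ be regular parameters of $T$ in which $g$ is a monomial.

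By $\LU(d)$ and Corollary \ref{Cor:finite}, the charts $\Lambda'$ for $t$ over $\Lambda$ form a directed family with union $\cO$.
The $\cO$-algebra $C$ is flat and finitely presented.
By \cite{EGA} (8.8.2) and (11.2.6), for large $\Lambda'$ there is a flat $\Lambda'$-algebra $C'$ of finite type with $C'\otimes_{\Lambda'}\cO=C$.
It is torsion free, hence a subring of $C$.
Enlarging $\Lambda'$, we may assume that $a_i\in\Lambda'[y]$, $g\in f\Lambda'[y]$ and $C'=\Lambda'[y,a/g]$.
We may also assume that $T':=C'_v$ contains $u_1,u_2$, and that each of $g$ and $t$ is a unit of $T'$ times a product of powers of $u_1,u_2$.

Let $h$ be the denominator of $\Lambda'$. It is a multiple of $t$, and $t$ has the least positive value in $F$. So $\Lambda'$ has regular parameters $(t,x_2,\ldots,x_e)$ in which $h$ is a monomial.
The local homomorphism
\[
T'/\fm_{\Lambda'}T'\longrightarrow T/tT
\]
is a localization of the base change by $\kappa(\Lambda')\to\kappa(\cO)$, so it is faithfully flat.
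The target has dimension one, and $u_1,u_2$ generate its maximal ideal. It follows that the same holds for the source.
By flatness over $\Lambda'$, we have $\dim T'=e+1$.
Since $t\in\langle u_1,u_2\rangle T'$, the maximal ideal of $T'$ is generated by $u_1,u_2,x_2,\ldots,x_e$.
Hence $T'$ is regular and $hg$ is a monomial in it.
So $T'$ is a chart for $fh$ over $\Lambda'[y]$, and by Lemma \ref{Lem:trans} a chart for $f$ over $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
If $\Lambda$ is a field, then $\dim\Lambda[y]=1$ and $\LU(d)$ applies.
By Proposition \ref{Prop:lower} and Remark \ref{Rk:ruled}, we may therefore assume that we are in Setup \ref{Setup}.
By Proposition \ref{Prop:discrete}, we may assume that $v(F^\times)$ is dense in $\IR$. Let $0\neq f\in R$.

Below we choose an element $r\in F$ with $0<v(r)<\delta$. To have $r\in\Lambda$, we replace $\Lambda$ by $\Lambda[r]_v$ and multiply $f$ by a denominator of $r$. This is allowed by Lemma \ref{Lem:trans}, and it does not change the roots of $f$.

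\smallskip

\emph{Case 1: $\delta$ is not attained.}
Choose $r$ with $\max\{0,\epsilon(f)\}<v(r)<\delta$. Then $f$ is a unit of the disc, and Proposition \ref{Prop:move} provides a chart.

\smallskip

\emph{Case 2: $\delta$ is attained.}
Let $Q$ have the least degree $n$ among the polynomials with $\epsilon(Q)=\delta$.
By Lemma \ref{Lem:delta}, and since $v$ is not exceptional, we have $\sup\{\epsilon(h)\mid\deg h<n\}<\delta$.
Choose $r$ such that $v(r)<\delta$ is positive, exceeds this supremum, and exceeds $v(y-\alpha)$ for each root $\alpha$ of $Q$ with $v(y-\alpha)<\delta$.
Then Proposition \ref{Prop:key} applies. In its notation, we write
\[
f=\sum_{i\in I}f_i\rho^i ,
\]
where the $f_i$ are units of the disc. Multiplying $f$ and $Q$ by non-zero elements of $\Lambda$, we may assume that $Q$, $q$ and all $f_i$ lie in $R$.

Let $S$ be the chart for $q\prod f_i$ given by Proposition \ref{Prop:key}, with denominator $g$.
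As $Q=q\rho$, the product $gQ$ is a monomial in $S$, and we may take it as the denominator.
The terms $f_i\rho^i$ are units of $S[1/gQ]$.
By Lemma \ref{Lem:delta}, the value of $f_i\rho^i$ is congruent to $iN\delta$ modulo $v(F^\times)\otimes\IQ$. So these values are pairwise distinct. Let the least one occur for $i=i_0$.
By Lemma \ref{Lem:toric}, there is a chart $S'$, with denominator $g'$, which contains all quotients $f_i\rho^i/f_{i_0}\rho^{i_0}$.
For $i\neq i_0$ they lie in its maximal ideal. Hence $f$ is $f_{i_0}\rho^{i_0}$ times a unit of $S'$, and so divides a power of $g'$.
Thus $S'$ is a chart for $f$ with denominator $fg'$.

\smallskip

The last assertion of the theorem follows from Corollary \ref{Cor:finite}.
\end{proof}

\section{Descent from the Completion and Proof of Theorem A}\label{sec:A}

A general regular local ring has no translations, but its completion does if it is unramified. We therefore need to descend charts.

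\begin{Lem}\label{Lem:descent}
Let $(R,\fm)$ be a regular local ring and $0\neq f\in R$. Let $v'$ be a valuation of $\Frac(\hR)$ dominating $\hR$, and let $v$ be its restriction to $\Frac(R)$.
Suppose $\tS=\hR[a/g]_{v'}$ is regular, where $a_i,g\in\hR$. Suppose further that $g$ is a monomial in $\tS$, that $f$ divides $g$ in $\tS$, and that $\fm^N\subset g\tS$ for some $N$.
Then $f$ has a chart over $R$ along $v$.
\end{Lem}

\begin{proof}
The ideal $\langle a,g\rangle+\fm^N\hR$ is of the form $J\hR$ for an ideal $J\subset R$.
We have $J\tS=g\tS$, so $J\tS=j\tS$ for some $j\in J$. It follows that $\tS=\hR[J/j]_{v'}$. Put $S:=R[J/j]_v$.
By flatness, $\hR[J/j]=R[J/j]\otimes_R\hR$.
Hence $S\to\tS$ is faithfully flat, and $S/\fm^nS=\tS/\fm^n\tS$ for all $n$.
In particular, the two rings have the same completion, and $S$ is regular.

Let $z_1,\ldots,z_c$ be the distinct prime factors of $g$ in $\tS$.
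Each prime $z_i\tS$ contains $\fm$, so it is extended from $S$. We may therefore take $z_i\in S$, and then $z$ is part of a regular system of parameters of $S$.
We have $fj\,\tS=z^A\tS$ for some exponent $A$, and faithful flatness gives $fj\,S=z^AS$.
So $S$ is a chart for $f$ with denominator $fj$.
\end{proof}

\begin{Obs}\label{Obs:hat}
Let $v$ be a valuation of rank one dominating a regular local ring $(R,\fm)$.
If a sequence $(x_n)$ in $R$ converges to $x\in\hR$, then $v(x_n)$ is eventually constant or tends to infinity. We denote the limit by $\hv(x)$.
The set $P:=\{x\mid\hv(x)=\infty\}$ is a prime ideal of $\hR$ with $P\cap R=0$.
The map $\hv$ defines a valuation dominating $\hR/P$, with the same value group and residue field as $v$.
\end{Obs}

\begin{proof}[Proof of Theorem \ref{Thm:A}]
By Corollary \ref{Cor:finite}, it suffices to find a chart for a given $0\neq f\in R$. We have $\LU(3)$ by Theorem \ref{Thm:LU3}.
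Case (3) is Proposition \ref{Prop:lower}, and (1) is a special case of (2).
So we assume (2), and we may assume that $v$ has rank one and that $\kappa_v$ is algebraic over $k$.
Let $P$ and $\hv$ be as in Observation \ref{Obs:hat}. We produce a ring $\tS$ as in Lemma \ref{Lem:descent}.

\smallskip

\emph{Case 1: $P\neq0$.}
Then $\dim\hR/P\leq3$, so $(\hR/P,\hv)$ is monomializable.
The lexicographic order on a regular system of parameters of $\hR_P$ defines a valuation dominating $\hR_P$ with residue field $\kappa(P)$. Let $v'$ be its composite with $\hv$. Then $v'$ restricts to $v$.
Lemma \ref{Lem:lift}, with $s=fx_1x_2x_3x_4$, gives a chart for $s$ over $\hR$ along $v'$ whose denominator $g$ does not lie in $P$.
As $\hv(g)$ is finite, the elements $x_i^M/g$ lie in $\cO_{v'}$ for large $M$.
By Lemma \ref{Lem:toric}, they lie in a larger chart $\tS$ whose denominator is a unit times a power of $g$. This $\tS$ has the required properties.

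\smallskip

\emph{Case 2: $P=0$.}
Put $v':=\hv$ and $y:=x_4$. By Cohen's structure theorem, $\hR=\Lambda[[y]]$, where $\Lambda$ is a complete regular local ring with parameters $(x_1,x_2,x_3)$ and residue field $k$.
Let $F:=\Frac(\Lambda)$. By (2), the restrictions of $v'$ to $F$ and to $F(y)$ have the same rational rank. So Theorem \ref{Thm:B} applies to $\Lambda[y]$.

Choose $M$ with $Mv'(y)>v(f)$. Write $f=f_0+y^Mf_1$, with $f_0\in\Lambda[y]$ and $f_1\in\hR$. Then $v'(y^M/f_0)>0$.
By Theorem \ref{Thm:B} and Lemma \ref{Lem:toric}, there is a chart $S_1=\Lambda[y][a/g]_{v'}$ for $f_0x_1x_2x_3y$ which contains $y^M/f_0$, and in which $g$ divides a power of each of $x_1,x_2,x_3,y$.
Put $\tS:=\hR[a/g]_{v'}$.
The ring $\hR$ is the completion of $\Lambda[y]$ at $\langle x_1,x_2,x_3,y\rangle$. As in the proof of Lemma \ref{Lem:descent}, the rings $S_1$ and $\tS$ therefore have the same completion.
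So $\tS$ is regular, $g$ is a monomial in it, and $g\tS$ contains a power of $\fm$.
Finally, $f=f_0\,(1+f_1y^M/f_0)$ is a unit multiple of $f_0$ in $\tS$, and so divides $g$.
\end{proof}

\section{Corollaries}\label{sec:cor}

The base in Theorem \ref{Thm:B} may be singular or ramified. This gives a variant of Theorem \ref{Thm:A} for families of curves.

\begin{Cor}\label{Cor:curves}
Let $Y\to Z$ be a smooth morphism of relative dimension one between integral schemes, where $Z$ is quasi-excellent of dimension at most three.
Let $\xi\in Y$ be a point whose image in $Z$ has an infinite residue field.
Then $(\cO_{Y,\xi},v)$ is monomializable for every valuation $v$ of rational rank one dominating $\cO_{Y,\xi}$.
\end{Cor}

\begin{proof}
Let $\Lambda$ be the local ring of $Z$ at the image of $\xi$, and let $F$ be its fraction field. Then $\cO_{Y,\xi}$ is a localization of an \'etale $\Lambda[y]$-algebra.
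A non-zero $f\in\cO_{Y,\xi}$ is algebraic over $F(y)$, so it divides some non-zero $f'\in\Lambda[y]$.
The restriction of $v$ to $F(y)$ is not exceptional, since an exceptional valuation has rational rank at least two.
Theorem \ref{Thm:B} gives a chart $S_1=\Lambda[y][a/g]_v$ for $f'$.
By flatness, $\cO_{Y,\xi}[a/g]_v$ is a localization of $S_1\otimes_{\Lambda[y]}\cO_{Y,\xi}$, and hence of an \'etale $S_1$-algebra.
So it is regular with the same parameters as $S_1$, and it is a chart for $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:C}]
Let $Y$ be a proper smooth model. The valuation $v$ has a center on $Y$.
Near this center, $Y$ is smooth of relative dimension one over an affine space over $A$, which has dimension three and infinite residue fields.
Let $\Spec(B)\subset X$ be an affine neighborhood of the center of $v$ on $X$.
By Corollaries \ref{Cor:curves} and \ref{Cor:finite}, a finite set of generators of the $A$-algebra $B$ lies in a chart.
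This chart is a regular local ring, essentially of finite type over $B$ and dominated by $v$.
\end{proof}

Since discriminants can be made monomial, we also reach singular fourfolds which need not have a known regular model.

\begin{Cor}
Let $R$ and $v$ be as in Theorem \ref{Thm:A}. Let $L$ be a finite separable extension of $\Frac(R)$ such that the degree of its Galois closure is invertible in $k$, and let $v_L$ extend $v$.
Then every finite subset of $\cO_{v_L}$ lies in a regular local ring with fraction field $L$, essentially of finite type over $R$ and dominated by $v_L$.
\end{Cor}

\begin{proof}
Let $f\in R$ be the discriminant of a primitive element of $L$ which is integral over $R$.
The ring $\cO_{v_L}$ is a localization of the integral closure of $\cO_v$ in $L$.
By Theorem \ref{Thm:A}, we can therefore choose $S$ such that $f$ is a monomial in $S$ and the given subset lies in $(S_L)_{v_L}$, where $S_L$ is the integral closure of $S$ in $L$.
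The covering $\Spec(S_L)\to\Spec(S)$ is \'etale outside the normal crossings divisor $V(f)$ and tamely ramified along it.
By Abhyankar's lemma it is Kummer \'etale, so $\Spec(S_L)$ is log regular.
A Noetherian log regular scheme has a resolution by a log blowing-up \cite{N}. We take its local ring at the center of $v_L$.
\end{proof}

\begin{Rk}\label{Rk:left}
We indicate where the three restrictions enter.
The residue field has to be infinite for a general $\beta$ to exist.
The ring $R$ in Theorem \ref{Thm:A} is assumed unramified in order to write $\hR=\Lambda[[y]]$.
Finally, suppose that $v$ is exceptional. Then every disc with $v(r)<\delta$ contains a root of a polynomial of degree less than $\deg Q$.
So the hypothesis of Proposition \ref{Prop:key} fails, and we do not know how to make $Q$ a monomial.
For an unramified excellent regular local ring of dimension four with infinite residue field, the proof of Theorem \ref{Thm:A} shows that this is the only remaining case.
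A valuation without embedded local uniformization would have rank one and an algebraic residue extension, it would satisfy $P=0$ in Observation \ref{Obs:hat}, and it would be exceptional for every presentation $\hR=\Lambda[[y]]$.
\end{Rk}

\begin{thebibliography}{CJSc}

\bibitem[A]{A}
S.~Abhyankar,
On the valuations centered in a local domain,
{\em Amer. J. Math.} {\bf 78} (1956), 321--348.

\bibitem[CJS]{CJS}
V.~Cossart, U.~Jannsen, and S.~Saito,
Desingularization: Invariants and Strategy,
{\em Lecture Notes in Mathematics} {\bf 2270}, Springer (2020); arXiv:0905.2191.

\bibitem[CJSc]{CJSc}
V.~Cossart, U.~Jannsen, and B.~Schober,
Invariance of Hironaka's characteristic polyhedron,
{\em Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat.} {\bf 113} (2019).

\bibitem[CP]{CP}
V.~Cossart and O.~Piltant,
Resolution of singularities of arithmetical threefolds,
{\em J. Algebra} {\bf 529} (2019), 268--535.

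\bibitem[Cu]{Cu}
S.~D.~Cutkosky,
Local uniformization of Abhyankar valuations,
arXiv:2003.06374.

\bibitem[CM]{CM}
S.~D.~Cutkosky and H.~Mourtada,
Defect and local uniformization,
{\em Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat.} {\bf 113} (2019).

\bibitem[EGA]{EGA}
A.~Grothendieck,
\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie,
{\em Publ. Math. IH\'ES} {\bf 28} (1966).

\bibitem[G]{G}
R.~Goward,
A simple algorithm for principalization of monomial ideals,
{\em Trans. Amer. Math. Soc.} {\bf 357} (2005), 4805--4812.

\bibitem[HP]{HP}
H.~Hauser and S.~Perlega,
Cycles of singularities appearing in the resolution problem in positive characteristic,
{\em J. Algebraic Geom.} {\bf 28} (2019); arXiv:1802.05010.

\bibitem[H]{H}
H.~Hironaka,
Characteristic polyhedra of singularities,
{\em J. Math. Kyoto Univ.} {\bf 7} (1967), 251--293.

\bibitem[ILO]{ILO}
L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.),
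Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents,
{\em Ast\'erisque} {\bf 363--364} (2014).

\bibitem[KK]{KK}
H.~Knaf and F.-V.~Kuhlmann,
Abhyankar places admit local uniformization in any characteristic,
{\em Ann. Sci. \'Ec. Norm. Sup.} {\bf 38} (2005), 833--846.

\bibitem[Mac]{Mac}
S.~MacLane,
A construction for absolute values in polynomial rings,
{\em Trans. Amer. Math. Soc.} {\bf 40} (1936), 363--395.

\bibitem[Mat]{Mat}
H.~Matsumura,
Commutative Ring Theory,
Cambridge University Press (1986).

\bibitem[N]{N}
W.~Nizio{\l},
Toric singularities: log-blow-ups and global resolutions,
{\em J. Algebraic Geom.} {\bf 15} (2006), 1--29.

\bibitem[NS]{NS}
J.~Novacoski and M.~Spivakovsky,
Reduction of local uniformization to the rank one case,
in {\em Valuation Theory in Interaction}, Eur. Math. Soc. (2014); arXiv:1204.4751.

\bibitem[PS]{PS}
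A.~Perry and S.~Schreieder,
Resolution of singularities in large characteristic,
in {\em Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Te]{Te}
M.~Temkin,
Inseparable local uniformization,
{\em J. Algebra} {\bf 373} (2013), 65--119.

\bibitem[Ti]{Ti}
C.~Tian,
Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent,
{\em preprint} (2026), arXiv:2608.20066.

\bibitem[Z]{Z}
O.~Zariski,
Local uniformization on algebraic varieties,
{\em Ann. of Math.} {\bf 41} (1940), 852--896.

\end{thebibliography}

\end{document}
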